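# Stable solutions of the one-phase combustion equation are one-dimensional up to dimension six

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\ge0$ be a combustion nonlinearity that is monotone near the right end of its support. We prove that for $n\le 6$ every nonnegative stable solution of $\Delta u=f(u)$ in $\mathbb R^n$ is constant or a planar front. No density, growth, symmetry or minimality assumption is made. For these nonlinearities this settles the stable conjecture of Fernández-Real and Ros-Oton in its full expected range. We also prove uniform nondegeneracy of local stable solutions for $n\le9$, and one-dimensional symmetry of monotone solutions for $n\le7$ with no assumption on their limits.

## 1. Introduction

We study nonnegative solutions of $\Delta u=f(u)$, where

$$f\in C^\infty([0,\infty)),\quad f(0)=0<f'(0),\quad f>0\text{ on }(0,1),\quad f=0\text{ on }[1,\infty),\quad 2\int_0^1f=1. \tag{H}$$

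Put $F(t)=2\int_0^tf$. The equation models flame propagation and has energy $\int|\nabla u|^2+F(u)$. At large scales it approximates the Bernoulli problem
$$\Delta w=0\ \text{ in }\{w>0\},\qquad|\nabla w|=1\ \text{ on }\partial\{w>0\}.$$
A *planar front* is a solution $V(e\cdot x+b)$ with $|e|=1$, where $V'=\sqrt{F(V)}$ and $V(0)=1$. A solution is *stable* if
$$Q(\phi):=\int|\nabla\phi|^2+f'(u)\phi^2\ge0\qquad\text{for all }\phi\in C_c^\infty .$$

### Previous results

Fernández-Real and Ros-Oton [FR] raised the analogue of De Giorgi's conjecture for this equation. Its stable form [K, Conjecture 1.4] says that nonconstant entire stable solutions are planar fronts if $n\le4$. The expected optimal range is $n\le6$, because the Bernoulli problem has a singular minimizing cone in $\mathbb R^7$ [DJ].

One-dimensional symmetry was known for stable solutions when $n=2$ [FV], and for axially symmetric stable solutions when $n\le5$ [FR]. In the dimensions allowed by the classification of cones, it was also known for:

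* minimizers (Audrito–Serra [AS]);
* monotone solutions with limits $0$ and $+\infty$ (Engelstein–Fernández-Real–Yu [EFY]);
* stable solutions for which a low sublevel set has uniformly positive density along the interface (Kamburov [K]).

Kamburov's hypothesis excludes the blow-downs $\alpha|x_n|$, $0\le\alpha\le1$, which are the main difficulty. To our knowledge the conjecture was open for every $n\ge3$, as was the nondegeneracy of stable solutions, a question raised in [K].

For *classical* stable solutions of the Bernoulli problem, nondegeneracy is proved in [KW], and rigidity in [CFFS] ($n=3$), [FS] ($n=4$) and [LZ] ($n=5,6$). Those theorems do not apply here, since blow-downs need not be classical. Moreover, two facing fronts do not interact in the Bernoulli problem, whereas here they attract each other. For the Allen–Cahn equation see [L+, C+, O2].

### New results

We always assume (H). We also use the condition

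$$f'\le0\ \text{ on }[t_1,1]\text{ for some }t_1\in(0,1), \tag{M}$$

which holds unless $f'$ changes sign infinitely often near $1$.

**Theorem 1.1.** *Assume (M) and let $n\le6$. Every stable solution $u:\mathbb R^n\to[0,\infty)$ is constant or a planar front. Without (M), the same conclusion holds unless $u(x)=o(|x|)$ at infinity.*

**Theorem 1.2.** *Assume (M), and let $n\le9$ and $0<\theta<1/2$. There is $c=c(n,f,\theta)>0$ such that every stable solution $u\geq 0$ in $B_R$ with $\theta\le u(0)\le1-\theta$ satisfies $\sup_{B_R}u\ge cR$.*

By scaling, this estimate holds for $\Delta u=\varepsilon^{-1}f(u/\varepsilon)$ uniformly in $\varepsilon$.

**Corollary 1.3.** *Assume (M) and let $n\le7$. Every solution $u:\mathbb R^n\to[0,\infty)$ with $\partial_nu>0$ is a planar front.*

Condition (M) is not part of the original conjecture. We use it only through Theorem 1.2, and do not know whether it can be removed. Positivity of $f$ on $(0,1)$ is needed, since an interior zero produces other monotone profiles. We do not construct a counterexample for $n=7$.

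### Results that we quote

**(A)** [AS, Theorem 1.4]. Let $u>0$ be an entire solution and $R_k\to\infty$. Suppose that $u(R_kx)/R_k\to(e\cdot x)_+$ uniformly in $B_1$, with $|e|=1$. Suppose also that $u(R_kx)\to0$ uniformly on $B_1\cap\{e\cdot x\le-\delta\}$ for each $\delta>0$. Then $u$ is a planar front.

**(B)** [CFRS, Theorem 1.2]. Let $n\le9$, and let $v\in C^2(B_1)$ be a stable solution of $-\Delta v=\tilde f(v)$ with $\tilde f\ge0$ locally Lipschitz. Then $\|v\|_{C^\alpha(\overline B_{1/2})}\le C\|v\|_{L^1(B_1)}$, with dimensional constants $\alpha,C>0$.

**(C)** Let $3\le m\le6$. Let $w\not\equiv0$ be a 1-homogeneous solution of the Bernoulli problem in $\mathbb R^m$, with $\Omega=\{w>0\}$ a smooth domain away from $0$. Let $\nu$ be the outer normal and $H=-w_{\nu\nu}$. If
$$\int_{\partial\Omega}H\phi^2\le\int_\Omega|\nabla\phi|^2\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^m\setminus\{0\}),$$
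then $w=(e\cdot x)_+$.

This is [CJK] for $m=3$ and [JS] for $m=4$. For $m=5,6$ it comes from the preprint [O1], and is recorded for stable cones in [Fe, Theorem 3 and Remark 4]. That case is used only for Theorem 1.1 and Corollary 1.3 with $n\ge5$.

**(D)** [DS, DFS]. There is $\bar\epsilon(n)>0$ with the following property. If a viscosity solution of the Bernoulli problem satisfies $(x_n-\bar\epsilon)_+\le w\le(x_n+\bar\epsilon)_+$ in $B_1$, then its free boundary is a smooth graph in $B_{1/2}$, and $w$ is a classical solution there.

### Method

Sections 3 and 4 reduce the problem to solutions asymptotic to the wedge $|x_n|$. Section 5 shows, in every dimension, that such a solution satisfies $u-|x_n|=O(|x|^\epsilon)$ for all $\epsilon>0$. As in [CFFS, LZ], we linearize to a Neumann problem. A bilinear stability inequality (Lemma 2.3) replaces the analysis of individual necks.

At the next order the attraction between the fronts acts as a boundary reaction, and Section 6 shows that it is unstable. We use the radial test function of [CFRS] and [CSP], which is exactly critical when $n=6$, together with a correction. The estimates for boundary reactions in [CSP, X] require a convex nonlinearity. We use only the sign of the reaction, so we never need to identify it.

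## 2. Preliminaries

We assume $n\ge2$ and $u\not\equiv0$, so $u$ is smooth and positive. Write $x=(x',y)\in\mathbb R^{n-1}\times\mathbb R$, and let $\nabla',\Delta'$ act in $x'$. We abbreviate $F=F(u)$ and $f=f(u)$, and set
$$g=\sqrt F,\qquad P=F-|\nabla u|^2 .$$
By (H), $g$ is comparable to $\min(u,1)$. Where $\nabla u\ne0$, put
$$\mathcal A^2=|\nabla u|^2\Big|\nabla\frac{\nabla u}{|\nabla u|}\Big|^2=|D^2u|^2-\big|\nabla|\nabla u|\big|^2=\sum_{i<j}\frac{|u_i\nabla u_j-u_j\nabla u_i|^2}{|\nabla u|^2},$$
and put $\mathcal A=0$ elsewhere. Since $P_i=2\sum_j(u_iu_{jj}-u_ju_{ij})$,
$$|\nabla P|\le C|\nabla u|\,\mathcal A. \tag{2.1}$$
Stable solutions satisfy the Sternberg–Zumbrun inequality [SZ]
$$\int\mathcal A^2\eta^2\le\int|\nabla u|^2|\nabla\eta|^2,\qquad\eta\in C^{0,1}_c. \tag{2.2}$$

In the rest of this section $u$ is entire. The first lemma extends Modica's estimate [M] to these unbounded solutions.

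**Lemma 2.1.** *We have $|\nabla u|+|D^2u|\le Cu$ and $P\ge0$. In particular $|\nabla u|\le g\le1$.*

*Proof.* The first bound follows from Harnack's inequality and interior estimates, because $f(u)/u$ and $f'(u)$ are bounded. If $u>1$ everywhere, then $u$ is constant. Otherwise $u$ is globally Lipschitz [CS, Theorem 1.2].

Let $M=\sup_{\{u\le2\}}(-P)_+$. We claim that $-P\le M$ everywhere. If not, then for small $\epsilon>0$ the supremum of $|\nabla u|^2-1-\epsilon(u-2)$ over $\{u\ge2\}$ exceeds $M$. Along a maximizing sequence $u$ is bounded. Hence a limit of translates of $u$ attains this supremum, at a point where $u>2$ and $|\nabla u|>1$. Near that point the maximized function has Laplacian $2|D^2u|^2$, so it is constant and $D^2u=0$. This forces $\nabla u=0$, a contradiction.

If $M>0$, a limit of translates therefore has $\min P=-M$. Where $\nabla u\neq0$,
$$\Delta P=2(f^2-|D^2u|^2)\le 2f\,\frac{\nabla u\cdot\nabla P}{|\nabla u|^2}.$$
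The strong maximum principle gives $P\equiv-M$. Then $|\nabla u|^2\ge M$ on $\mathbb R^n$, which is impossible for a nonnegative function. ∎

**Lemma 2.2.** *If $u(x_0)\ge\theta>0$, then $m(r):=\int_{B_r(x_0)}F\ge c_\theta r^n$ for $r\ge1$.*

*Proof.* Harnack's inequality gives $m(1)\ge c_\theta$. Since $\operatorname{div}(g\nabla u)\ge gf$, we have $\int_{B_r}gf\le m'(r)$. Also $|\nabla F|\le2gf$, and $F\le Cgf$ where $u\le1/2$. The Sobolev inequality for $F1_{B_r}\in BV$ gives $|\{u>1/2\}\cap B_r|\le C(m')^{n/(n-1)}$. Thus $m\le Cm'+C(m')^{n/(n-1)}$, so $m'\ge c_\theta m^{(n-1)/n}$ for $r\ge1$. ∎

Now let $u$ be stable. Call solutions of $Lw:=\Delta w-f'(u)w=0$ *Jacobi fields*. The derivatives $u_i$ are Jacobi fields, and there is a positive Jacobi field $\psi$ [FCS]. Put $D_\psi w=\psi\nabla(w/\psi)$. Testing $\operatorname{div}(\psi^2\nabla(w/\psi))=0$ with $\eta^2w/\psi$, as in [AC], gives
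$$\int|D_\psi w|^2\eta^2\le4\int w^2|\nabla\eta|^2 \tag{2.3}$$
for every Jacobi field $w$.

**Lemma 2.3.** *For $\eta\in C_c^{0,1}$,*
$$\int\mathcal A^2\eta^2\le C\Big(\int|\nabla'u|^2|\nabla\eta|^2\Big)^{1/2}\Big(\int|\nabla u|^2|\nabla\eta|^2\Big)^{1/2}.$$

*Proof.* Fix $i<j$ and $\lambda>0$, and let $\rho_\lambda^2=\lambda u_i^2+\lambda^{-1}u_j^2$. The field
$$J=u_i\nabla u_j-u_j\nabla u_i=u_iD_\psi u_j-u_jD_\psi u_i$$
is divergence free. Quotients below are taken to be zero where $\rho_1=0$. By Cauchy–Schwarz and (2.3),
$$\int\frac{|J|^2}{\rho_\lambda^2}\eta^2\le4\int\rho_\lambda^2|\nabla\eta|^2 .$$
On $\{\rho_1>0\}$ define $\vartheta=\arg\frac{u_i+\mathrm iu_j}{\lambda u_i+\mathrm iu_j}\in(-\frac\pi2,\frac\pi2)$. Then $\nabla\vartheta=J/\rho_1^2-J/\rho_\lambda^2$. Locally $|J|\le C\rho_1$, so $\vartheta J$, extended by zero, is locally Lipschitz. Integrating $\operatorname{div}(\vartheta J\eta^2)$ gives
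$$\int\frac{|J|^2}{\rho_1^2}\eta^2\le\int\frac{|J|^2}{\rho_\lambda^2}\eta^2+\pi\int|J||\eta||\nabla\eta|\le(4+2\pi)\int\rho_\lambda^2|\nabla\eta|^2 .$$
Optimize in $\lambda$ and sum over $i<j$, using $\rho_1\le|\nabla u|$ and $i<n$. ∎

**Lemma 2.4.** *For $\epsilon>0$ let $\mathcal X_\epsilon=\{u\le1,\ \epsilon F\le P\le1-\epsilon\}$. Then $\int_{B_R\cap\mathcal X_\epsilon}F\le C_\epsilon R^{n-2}$ for $R\ge1$.*

*Proof.* We claim that for some $k$,
$$u(x)^2\le k\int_{B_k(x)}\sum_i|D_\psi u_i|^2\qquad\text{for all }x\in\mathcal X_\epsilon .$$
The lemma follows by integrating in $x$ and using $F\le Cu^2$ and (2.3).

Suppose the claim fails at points $x_k$. We may assume $u(x_k)\to a\in[0,1]$. By Harnack's inequality, $u(x_k+\cdot)/u(x_k)$ and $\psi(x_k+\cdot)/\psi(x_k)$ subconverge in $C^1_{\rm loc}$ to positive functions $U$ and $\Psi$. They satisfy $\nabla U=\Psi\tau$ for a constant vector $\tau$. Also $\Delta U=f(aU)/a$, which is read as $f'(0)U$ when $a=0$.

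If $\tau=0$, then $U\equiv1$. Hence $a=1$ and $P(x_k)\to1$.

If $\tau\neq0$, then $U$ is a strictly monotone positive function of one variable. So either $a>0$ and $aU$ is a planar front, or $a=0$ and $U$ is an exponential. In both cases $(P/F)(x_k)\to0$.

Each alternative contradicts $x_k\in\mathcal X_\epsilon$. ∎

We will select scales using the classical Pólya peaks.

**Lemma 2.5.** *Let $\Phi>0$ be continuous on $[1,\infty)$, with finite order $\beta=\limsup_{R\to\infty}\log\Phi(R)/\log R$. There are $R_k\to\infty$ and $\epsilon_k\downarrow0$ such that $\Phi(R_k)\ge R_k^{\beta-\epsilon_k}$ and*
$$\Phi(tR_k)\le\max(t^{\beta+\epsilon_k},t^{\beta-\epsilon_k})\,\Phi(R_k)\qquad\text{for }t\ge1/R_k.$$

*Proof.* Let $\varphi(s)=\log\Phi(e^s)-\beta s$ and $0<\epsilon<1/8$. There are arbitrarily large $s_0$ such that $\varphi(s_0)\ge-\epsilon^2s_0$ and $\varphi(s)\le\epsilon^2(s+s_0)$ for all $s\ge0$. Let $s_1$ maximize $\varphi(s)-\epsilon|s-s_0|$. Then $s_1\ge s_0/2$, $\varphi(s_1)\ge-\epsilon s_1$, and $\varphi(s)\le\varphi(s_1)+\epsilon|s-s_1|$. Take $R=e^{s_1}$. ∎

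## 3. Nondegeneracy: proof of Theorem 1.2

Let $h(r)=\sup_{B_r}u$. It suffices to find $\lambda_0(n,f,\theta)>0$ such that $h(r)\le\lambda_0r$ implies $h(r/8)\le h(r)/8$. Indeed, if $h(R)\le\lambda_0R$, iteration would then give $u(0)=0$.

Suppose there is no such $\lambda_0$. Then there is a sequence of solutions $u$ and radii $r$, whose index $k$ we mostly omit, with
$$\lambda:=h(r)/r\to0,\qquad h(r/8)>h(r)/8 .$$
Since $h(r)\ge\theta$, we have $r\to\infty$. Put $v_k(x)=u(rx)/h(r)$. By (B) applied to $-v_k$, these functions are bounded in $C^\alpha(\overline B_{1/2})$. In particular $\operatorname{osc}_{B_1}u\le Ch(r)r^{-\alpha}$. This oscillation is bounded below, because no constant in $[\theta,1-\theta]$ is a solution. Hence $h(r)\to\infty$.

Along a subsequence, $v_k\to v\ge0$ uniformly in $B_{1/2}$. We have $v(0)=0$ and $\sup_{B_{1/8}}v\ge1/8$, and $v$ is harmonic in $\{v>0\}$. We will show that $v$ is harmonic in $B_{1/4}$, contradicting the strong maximum principle.

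Let $s=\sqrt{1-P}=\sqrt{|\nabla u|^2+1-F}\ge|\nabla u|$. By (2.1), $s$ is locally Lipschitz and $|\nabla s|\le C\mathcal A$ almost everywhere. Caccioppoli's inequality gives $\int_{B_{3r/4}}|\nabla u|^2\le C\lambda^2r^n$. Moreover $s=|\nabla u|$ on $\{u>1\}$, and this set fills a fixed fraction of $B_{r/2}$ because $v\not\equiv0$. By (2.2) and Poincaré's inequality,
$$\int_{B_{r/2}}s^2+r^2|\nabla s|^2\le C\lambda^2r^n. \tag{3.1}$$

Fix a Lipschitz function $\zeta:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and vanishes on $[\sqrt{1-F(t_1)},\infty)$. Let $\eta$ be a standard cutoff between $B_{r/4}$ and $B_{r/2}$, and put $\xi=\zeta(s)\eta$. Where $\xi\ne0$ we have $u>t_1$, and so $f'(u)\le0$. Since
$$\int f^2\xi^2=\int f\xi^2\Delta u=-\int f'(u)|\nabla u|^2\xi^2-2\int f\xi\,\nabla u\cdot\nabla\xi,$$
the inequality $Q(s\xi)\ge0$ and (3.1) give
$$\int f^2\xi^2\le-2\int f'(u)s^2\xi^2+4\int s^2|\nabla\xi|^2\le2\int|\nabla(s\xi)|^2+4\int s^2|\nabla\xi|^2\le C\lambda^2r^{n-2}.$$
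Also $1-\zeta(s)^2\le Cs$, so
$$\int f\,(1-\zeta(s)^2)\eta^2=-\int\nabla u\cdot\nabla\big[(1-\zeta(s)^2)\eta^2\big]\le C\lambda^2r^{n-1}.$$

Thus in $B_{1/4}$ the function $\Delta v_k=(r/\lambda)f(u(r\,\cdot))$ is the sum of a term bounded in $L^2$ and a term that is $O(\lambda)$ in $L^1$. It follows that $v\in W^{2,2}_{\rm loc}(B_{1/4})$. Then $\Delta v=0$ almost everywhere on $\{v=0\}$, so $v$ is harmonic. ∎

## 4. Blow-downs

**Proposition 4.1.** *Let $u>0$ be an entire stable solution. Suppose that $n\le6$, or that $n=7$ and $\partial_7u>0$. Then $u$ is a planar front, or $u=o(|x|)$, or*
$$\min_{|e|=1}\ \sup_{B_R}\big|u-|e\cdot x|\big|=o(R)\qquad\text{as }R\to\infty. \tag{4.1}$$

*Proof.* **Limits.** As in [W, KrW], we keep track of the limit of $F(u)$. Given $R_k\to\infty$ and points $x_k$ with $u(x_k)=O(R_k)$, put
$$u^k=u(x_k+R_k\,\cdot)/R_k,\qquad\chi_k=F(R_ku^k),\qquad P_k=\chi_k-|\nabla u^k|^2 .$$
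A subsequence of $u^k$ converges locally uniformly to a 1-Lipschitz function $w\ge0$ that is harmonic in $\{w>0\}$. The measures $\Delta u^k\ge0$ are locally bounded, so the convergence is strong in $H^1_{\rm loc}$. By (2.1) and (2.2), $P_k$ is bounded in $H^1_{\rm loc}$. Hence $\chi_k\to\chi$ in $L^1_{\rm loc}$ along a subsequence.

Let $\mathcal L$ be the set of all such pairs $(w,\chi)$. By a diagonal argument, it contains the blow-ups of its elements at zeros of $w$. Each pair in $\mathcal L$ has the following properties.

1. $\chi\in\{0,1\}$ almost everywhere, because $\int_{B_R(x)}f\le CR^{n-1}$. Also $\chi=1$ on $\{w>0\}$, and $\chi-|\nabla w|^2\in H^1_{\rm loc}$. In particular $\chi$ is locally constant in the interior of $\{w=0\}$.
2. $\int_{B_r(x)}\chi\ge cr^n$ for all $x\in\overline{\{w>0\}}$ and $r>0$, by Lemma 2.2.
3. Inequality (2.2) holds for $w$, with the integrals taken over $\{w>0\}$. This follows from Fatou's lemma and the strong convergence.

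Consider the Weiss energy
$$W(x_0,r)=r^{-n}\int_{B_r(x_0)}(|\nabla u|^2+F)-r^{-n-1}\int_{\partial B_r(x_0)}u^2 .$$
Pohozaev's identity gives
$$\partial_rW=2r^{-n-2}\int_{\partial B_r(x_0)}\big((x-x_0)\cdot\nabla u-u\big)^2+2r^{-n-1}\int_{B_r(x_0)}uf .$$
Since $u$ is Lipschitz, $W_\infty=\lim_{r\to\infty}W(x_0,r)$ is finite and independent of $x_0$.

For a pair in $\mathcal L$, define $W$ with $\chi$ in place of $F$. It is nondecreasing in $r$ and at most $W_\infty$. If $W(x_0,\cdot)$ is constant, then $w$ is 1-homogeneous about $x_0$, and $W(x_0,r)=r^{-n}\int_{B_r(x_0)}\chi$. When this happens with $x_0=0$ we call the pair a *cone*. Blow-ups at zeros of $w$ are cones, and so are the blow-downs of $u$, meaning the limits with $x_k=0$. By Lemma 2.2, $0<W_\infty\le|B_1|$.

**Case 1: $W_\infty<|B_1|$.** Call a cone *nontrivial* if $\chi\not\equiv0$. Blow-downs of $u$ are nontrivial, and by property 2 so are blow-ups at free boundary points. In a nontrivial cone $\chi$ is not constant, so $w\not\equiv0$ by property 1.

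Suppose a nontrivial cone has $w=0$ on $\{e\cdot x\le0\}$, with $|e|=1$. Testing the nonnegative measure $\Delta_{S^{n-1}}w+(n-1)w$ with $e\cdot x$ shows that $w$ is harmonic in $\{e\cdot x>0\}$. So $w=\alpha(e\cdot x)_+$. Property 1 now forces $\chi=1_{\{e\cdot x>0\}}$ and $\alpha=1$. We call this cone *flat*.

Consequently every $w$ in $\mathcal L$ is a viscosity solution of the Bernoulli problem. Indeed, if $\phi_+$ touches $w$ from below at a free boundary point, then $|\nabla\phi|\le1$ there because $w$ is 1-Lipschitz. If it touches from above, the blow-up is flat, so $|\nabla\phi|\ge1$. By property 2 and (D), $w$ is classical near every point at which it has a flat blow-up.

We claim that every nontrivial cone is flat. If not, choose a non-flat one for which the space of translations preserving $w$ has maximal dimension $n-m$. At a free boundary point outside this space, blow-ups are invariant in one more direction, so they are flat. Thus $w$, viewed on $\mathbb R^m$, is classical away from $0$.

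By the Faber–Krahn inequality, each component of $\Omega=\{w>0\}$ covers at least half of the sphere. Since $\chi\not\equiv1$, $\Omega$ is connected. If $m\le2$, then $\Omega$ is a half-space and the cone is flat.

Let $m\ge3$. Property 3 descends to $\mathbb R^m$ by using long cutoffs in the other variables. By homogeneity $\nabla w\ne0$ in $\Omega$, and $H=\partial_\nu|\nabla w|$ on $\partial\Omega$. Given $\phi\in C_c^\infty(\mathbb R^m\setminus\{0\})$, take $\eta=\phi/|\nabla w|$ on $\overline\Omega$. Integration by parts gives
$$\int_\Omega|\nabla\phi|^2-\int_{\partial\Omega}H\phi^2=\int_\Omega|\nabla w|^2|\nabla\eta|^2-\mathcal A^2\eta^2\ge0 .$$
If $m\le6$, the cone is flat by (C).

If $m=7$, then $w_7\ge0$ and $w_7\not\equiv0$. Since $|\nabla w|\le1$, we have $H\ge0$, and so $\partial_\nu w_7=Hw_7\ge0$. Hopf's lemma at a minimum of the 0-homogeneous harmonic function $w_7$ shows that it is a positive constant in $\Omega$. Hence $H\equiv0$. Hopf's lemma for the subharmonic function $|\nabla w|^2$ then gives $D^2w=0$, so the cone is flat. This proves the claim.

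A blow-down of $u$ is therefore flat. Lemma 2.2 supplies the second hypothesis of (A), and so $u$ is a planar front.

**Case 2: $W_\infty=|B_1|$.** Every blow-down has $\chi\equiv1$. At each zero $x_0$ of $w$ we get $W(x_0,0+)=|B_1|=W_\infty$. So $w$ is 1-homogeneous about each of its zeros, and its zero set is a linear subspace. A subspace of codimension at least two would be removable, contradicting the strong maximum principle. Since also $|\nabla w|^2\in H^1_{\rm loc}$, it follows that $w=\alpha|e\cdot x|$ with $0\le\alpha\le1$.

Suppose $0<\alpha<1$, and put $\bar P=1-\alpha^2$. Then $P_k\to\bar P$ in $L^2_{\rm loc}$, and $P_k$ is bounded in $H^1_{\rm loc}$. So for $0\le\eta\in C_c^\infty$,
$$\int(P_k-\bar P)^2\eta\,\Delta u^k\le\int\big|\nabla[(P_k-\bar P)^2\eta]\big|\to0 .$$
For small $\epsilon$, the set $\{u\le1,\ |P-\bar P|\le\epsilon\}$ lies in $\mathcal X_\epsilon$, and $f\le C_\epsilon F$ on it. By Lemma 2.4, its local contribution to the mass of $\Delta u^k$ is $O(1/R_k)$. Together these facts give $\Delta w=0$, which is false.

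So the continuous function $R^{-1}\sup_{B_R}u$ has no limit points at infinity other than $0$ and $1$. It therefore tends to one of them, which gives the remaining two alternatives. ∎

## 5. The distance to the wedge

In this section $n$ is arbitrary and $u$ is an entire stable solution. Constants do not depend on the choice of orthonormal coordinates. Let $\mathcal C_R=\{|x'|<R,\ |y|<R\}$.

**Lemma 5.1.** *There is $K=K(n)$ with the following property. If $h\ge1$, $Kh\le t\le R$, and $\big|u-|y|\big|\le h$ in $\mathcal C_{4R}$, then*
$$\int_{\mathcal C_{2R}}|\nabla'u|^2\le Ch^2R^{n-2}, \tag{5.1}$$
$$\int_{|x'|<R/2}(1-|u_n|)(x',\pm t)\,dx'\le CR^{n-2}\big(1+h\sqrt{t/R}\big). \tag{5.2}$$

*Proof.* Put $v=u-|y|$. For $K$ large, on $\mathcal C_{3R}\cap\{|y|\ge Kh\}$ we have $u>1$, $\Delta v=0$ and $|\nabla v|\le Ch/|y|\le1/8$.

The field $X=(F+|\nabla u|^2)e_n-2u_n\nabla u$ is divergence free. It satisfies
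$$|X|\le2F,\qquad|X'|\le2|\nabla'u|,\qquad X_n=P+2|\nabla'u|^2\ge F-u_n^2 .$$
In particular $X_n\ge1-|u_n|$ where $u>1$.

Let $\zeta(x')$ be a standard cutoff between the radii $2R$ and $3R$. Set
$$M=\sup_{|y|\le2R}\int X_n\zeta^2\,dx',\qquad E=\int_{|y|<2R}|\nabla'u|^2\zeta^2 .$$
At $y=2R$ we have $X_n\le Ch/R$. The divergence theorem therefore gives
$$M\le ChR^{n-2}+CR^{n/2-1}E^{1/2}.$$
The region $|y|<Kh$ contributes at most $KhM$ to $E$. In each of the two remaining regions, test $\Delta v=0$ with $v\zeta^2$, using $|v|\le h$ and $|v_y|\le X_n$ on the horizontal faces. This yields
$$E\le ChM+Ch^2R^{n-2}.$$
The two inequalities imply (5.1) and $M\le ChR^{n-2}$. Lemma 2.3 then gives
$$\int_{\mathcal C_R}\mathcal A^2\le ChR^{n-3}. \tag{5.3}$$

To separate the two sides of the wedge, define
$$\sigma=\Theta\Big(\frac{u_n}{\max(|\nabla u|,g/2)}\Big),$$
where $\Theta=0$ on $(-\infty,\frac14]$, $\Theta=1$ on $[\frac12,\infty)$, and $\Theta$ is linear in between. In $\mathcal C_R$ we have $\sigma=1$ for $y\ge Kh$ and $\sigma=0$ for $y\le-Kh$.

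Let $Z=\mathcal C_R\cap\{0<\sigma<1\}$. On $Z$ we have $g/8<u_n<g/2$, and so $F\le\frac43X_n$. Hence
$$\int_ZF\le ChM\le Ch^2R^{n-2}. \tag{5.4}$$
Almost everywhere on $Z$, one of the following holds.

* $|\nabla u|>g/2$. Then $F|\nabla\sigma|\le Cg\mathcal A$.
* $|\nabla u|\le g/2$ and $u>1$. Then $D^2u$ is trace free, so $|D^2u|^2\le n\mathcal A^2$, and the same bound holds.
* $|\nabla u|\le g/2$ and $u\le1$. Then the point lies in $\mathcal X_{1/64}$, and $|\nabla\sigma|\le C$ by Lemma 2.1.

By (5.3), (5.4) and Lemma 2.4,
$$\int_{\mathcal C_R}F|\nabla\sigma|\le CR^{n-2}\big(1+h\sqrt{h/R}\big).$$

Let $\zeta_1(x')$ be a standard cutoff between the radii $R/2$ and $R$. Then
$$\int X_n(x',t)\zeta_1\,dx'=\int_{|y|<t}X\cdot\nabla(\sigma\zeta_1)\le2\int_{\mathcal C_R}F|\nabla\sigma|+\frac CR\int_{\mathcal C_R\cap\{|y|<t\}}|\nabla'u| .$$
By (5.1), the last term is at most $ChR^{n-2}\sqrt{t/R}$. Since $h\le t$, this proves (5.2) at height $t$. For height $-t$, use $1-\sigma$ in place of $\sigma$. ∎

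**Proposition 5.2.** *If (4.1) holds, then after a rotation*
$$\big|u-|y|\big|\le C_\epsilon(1+|x|)^\epsilon\qquad\text{for every }\epsilon>0. \tag{5.5}$$

*Proof.* Let $h(R)=1+\min_{|e|=1}\sup_{B_R}\big|u-|e\cdot x|\big|$, and let $e(R)$ be a minimizer. For $r\le r'$,
$$\sup_{B_1}\big||e(r)\cdot x|-|e(r')\cdot x|\big|\le2h(r')/r. \tag{5.6}$$
Let $\gamma\in[0,1]$ be the order of $h$. If $\gamma=0$, summing (5.6) over dyadic radii gives (5.5). So suppose $\gamma>0$.

Take $R_k$ from Lemma 2.5, and put $h_k=h(R_k)$. Then $h_k\to\infty$ and $h_k/R_k\to0$. For each $k$, choose coordinates with $e(R_k)=e_n$. By Lemma 2.5 and (5.6),
$$\big|u-|y|\big|\le Ch_kt^{3/2}\quad\text{in }B_{tR_k},\qquad t\ge1 .$$
Hence the functions
$$v_k^\pm(x',y)=\frac{u(R_kx',\pm R_ky)-R_ky}{h_k}$$
subconverge locally smoothly in $\{y>0\}$ to harmonic functions $v^\pm$ with $|v^\pm|\le C(1+|x|)^{3/2}$.

For $\Lambda\ge1>\delta>0$, estimate (5.2) gives
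$$\int_{|x'|<\Lambda}|\partial_yv^\pm_k(x',\delta)|\,dx'\le C_\Lambda\big(h_k^{-1}+\sqrt\delta\big)$$
for large $k$. Let $k\to\infty$ and then $\delta\to0$. By Green's formula, the even extensions of $v^\pm$ are harmonic in $\mathbb R^n$. Liouville's theorem gives $v^\pm=a^\pm+p^\pm\cdot x'$.

*We have $a^\pm=0$.* Fix $t\in(0,1)$. By (5.6), $1-|e(tR_k)\cdot e_n|\le C(h_k/tR_k)^2$. Evaluating at $\pm tR_ke_n$ gives $|v_k^\pm(0,t)|\le h(tR_k)/h_k+o(1)$. So $|a^\pm|\le t^\gamma$, and we let $t\to0$.

*We have $p^-=-p^+$.* Otherwise $v^++v^-\ge2$ for $x'$ in some disc $D$. Since $|u_n|\le1$, for $x'\in D$ and $|y|\le1$ we get
$$2u(R_kx',R_ky)\ge h_k(v_k^++v_k^-)(x',1)\ge h_k>2$$
for large $k$. So $u(R_k\,\cdot)/R_k$ is harmonic in $D\times(-1,1)$. This is impossible, because it converges to $|y|$.

The limit is thus an infinitesimal rotation of the wedge. Let $\hat e_k$ be the unit vector in the direction $e_n+(h_k/R_k)(p^+,0)$. Then $u=R_k+o(h_k)$ on the two discs $B_{2R_k}\cap\{\hat e_k\cdot x=\pm R_k\}$. Since $|\nabla u|\le1$,
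$$u\ge|\hat e_k\cdot x|-o(h_k)\qquad\text{in }B_{3R_k/2}\cap\{|\hat e_k\cdot x|\le R_k\}. \tag{5.7}$$
Let $\rho_k=u(x_k)$ be the maximum of $u$ on $\overline B_{R_k}\cap\hat e_k^\perp$. Then $\rho_k=o(R_k)$, and $u\le|\hat e_k\cdot x|+\rho_k$ in $B_{R_k}$. By (5.7) and the definition of $h_k$, we must have $\rho_k\ge h_k/2$ for large $k$.

Therefore $u(x_k+\rho_k\,\cdot)/\rho_k$ subconverges to a 1-Lipschitz function $w$ on $\mathbb R^n$. It is harmonic where positive, with $w\ge|y|$ and $w(0)=1$. The function $w-|y|\ge0$ is harmonic off $\{y=0\}$ and nonincreasing in $|y|$, so it is superharmonic. It is positive at $0$, hence everywhere. Then $w$ is a positive entire harmonic function, hence constant. This contradicts $w\ge|y|$. ∎

## 6. The wedge is unstable

The following lemma prevents energy from concentrating on $\{y=0\}$. Write $\mathcal C_r^+=\mathcal C_r\cap\{y>0\}$.

**Lemma 6.1.** *There is a dimensional function $\omega$ with $\omega(0+)=0$ and the following property. If $v$ and $\psi$ are harmonic in $\mathcal C_2^+$, with $\psi>0$ and $v_y\le0$, then*
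$$\int_{\mathcal C_1^+\cap\{y<\delta\}}|\nabla v|^2\le\omega(\delta)\int_{\mathcal C_2^+}\big(|\nabla v|^2+\mathcal B^2\big),\qquad\text{where }\mathcal B^2=\sum_{i<n}|D_\psi v_i|^2 .$$

*Proof.* For $K\ge4$, let
$$U=\{|x'|<4K,\ \tfrac12<y<4K\},\qquad U'=\{|x'|<K,\ 1<y<2\}.$$
We claim that every such pair $(v,\psi)$ defined in $U$ satisfies
$$\int_{U'}|\nabla v|^2\le CK^{-1/2}\int_U|\nabla v|^2+C_K\int_U\mathcal B^2. \tag{6.1}$$

First suppose $\mathcal B\equiv0$. Then $\nabla'v=\psi\tau$ with $\tau$ constant. After a rotation in $x'$ we have $v=v(x_1,y)$ and $v_1\ge0$. The function $G=e^{-\mathrm i\pi/4}(v_1-\mathrm iv_y)$ is holomorphic, with $|\arg G|\le\pi/4$. Unless $G\equiv0$, it has no zeros. Then $\Phi=\operatorname{Re}G^{4/3}$ is a positive harmonic function of two variables, with $\frac12|G|^{4/3}\le\Phi\le|G|^{4/3}$.

Put $\Phi_0=\Phi(0,K)$. For $1<y<2$,
$$\sup_{|x_1|<K}\Phi(x_1,y)\le CK\Phi_0,\qquad\int_{-K}^K\Phi(x_1,y)\,dx_1\le CK\Phi_0 .$$
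The first bound is Harnack's inequality in the disc of radius $K$ about $(x_1,K+\frac12)$. The second follows from the Poisson formula in $(-2K,2K)\times(y,y+2K)$ and Harnack's inequality. Hence $\int_{U'}|\nabla v|^2\le CK^{n-2}(K\Phi_0)^{3/2}$. Harnack's inequality also gives $\int_U|\nabla v|^2\ge cK^n\Phi_0^{3/2}$. This proves (6.1) when $\mathcal B\equiv0$.

The general case follows by compactness, after doubling $C$. Indeed, normalize a sequence of counterexamples by $\int_U|\nabla v|^2=1$ and $\psi(Ke_n)=1$. It subconverges locally smoothly to a pair with $\mathcal B\equiv0$ that violates the bound just proved.

Now let $\delta\le1/(4K)$. For each dyadic $t\le\delta$, cover $\mathcal C_1^+\cap\{t<y<2t\}$ by horizontal translates of $tU'$. Choose them so that the corresponding translates of $tU$ lie in $\mathcal C_2^+$ and have bounded overlap. Each point then lies in at most $C\log K$ of the larger sets, counting all $t$. Summing the rescaled inequalities (6.1) gives
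$$\int_{\mathcal C_1^+\cap\{y<\delta\}}|\nabla v|^2\le CK^{-1/2}\log K\int_{\mathcal C_2^+}|\nabla v|^2+C_K\delta^2\int_{\mathcal C_2^+}\mathcal B^2 .$$
Choose $K$ large and then $\delta$ small. ∎

**Proposition 6.2.** *No stable solution in $\mathbb R^6$ satisfies (5.5).*

*Proof.* Suppose that $u$ does. If $u$ depended only on $y$, then $P$ would be constant. It would vanish at infinity and be positive at the minimum of $u$, which is absurd. So after a translation we may assume $\nabla'u(0)\ne0$. Set
$$E(R)=\int_{B_R}|\nabla'u|^2,\qquad E_*(R)=\sup_{t\ge1}t^{-5}E(tR),$$
and let $\beta$ be the order of $E$. By (5.1) and (5.5), $\beta\le4$. In particular $E_*$ is finite.

**Step 1: $\beta\ge3$.** For a function $v$, put $a=x'\cdot\nabla'v$ and
$$I'(v,\eta)=\int a^2|\nabla\eta|^2-3|\nabla'v|^2\eta^2-|\nabla'v|^2\,x'\cdot\nabla'\eta^2+2a\,\nabla'v\cdot\nabla'\eta^2 .$$
For smooth $v$, integration by parts in $x'\in\mathbb R^5$ gives
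$$I'(v,\eta)=\int a^2|\nabla\eta|^2-2a\,\Delta'v\,\eta^2. \tag{6.2}$$
When $v=u$ we have $La=2\Delta'u$. Hence $I'(u,\eta)=Q(a\eta)\ge0$.

Let $\zeta_R$ be a standard cutoff between $B_R$ and $B_{2R}$. Suppose $\beta<\mu<3$, and take $\eta=\min(1,|x|^{-\mu/2})\zeta_R$. On $B_R\setminus B_1$, the integrand of $I'(u,\eta)$ is at most
$$|x|^{-\mu}\Big[\big(\tfrac{\mu^2}4-2\mu\big)\frac{a^2}{|x|^2}+(\mu-3)|\nabla'u|^2\Big]\le0 .$$
Thus $3E(1)\le CR^{-\mu}E(2R)\to0$, a contradiction.

**Step 2: energy outside a thin slab.** Let $R$ be large, and put $\ell=R^{1/8}$ and $\tilde u=u-|y|$. Suppose $|x'|\le2R$ and $|y|\ge\ell$. By (5.5) with $\epsilon=1/16$, we have $|\tilde u|\le C|y|^{1/2}$ and $u>1$ in $B_{|y|/2}(x)$. So $\tilde u$ and $\psi$ are harmonic in this ball, and
$$|\nabla\tilde u(x)|\le C|y|^{-1/2}. \tag{6.3}$$

Consider $y\ge\ell$, and let $q=1-u_n\ge0$. Since $q_y=\Delta'u$, interior estimates give
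$$y^2q_y(x)^2\le Cy^{-6}\int_{B_{y/2}(x)}|\nabla'u|^2 .$$
For $y\ge3R$ this yields $|q_y|\le Cy^{-4}(y/R)^{5/2}E_*(R)^{1/2}$. Integrating from $y=\infty$, we get $q(x',3R)^2\le CR^{-6}E_*(R)$. Now integrate in $x'$ the Hardy inequality
$$\int_\ell^{3R}q^2\,dy\le6R\,q(x',3R)^2+4\int_\ell^{3R}y^2q_y^2\,dy,$$
and argue in the same way for $y\le-\ell$. By Fubini's theorem,
$$\int_{\{|x'|<2R,\ \ell<|y|<3R\}}|\nabla\tilde u|^2\le CE_*(R). \tag{6.4}$$
Apply Lemma 6.1 to $\tilde u$ in $\ell e_n+\mathcal C_{2R}^+$ and in its mirror image. With (6.4) and (2.3), this gives
$$\int_{\{|x'|<R,\ \ell<|y|<\delta R\}}|\nabla\tilde u|^2\le C\omega(\delta)E_*(R). \tag{6.5}$$

**Step 3: energy inside the slab.** Let $\Sigma=\{|x'|<R,\ |y|<\ell\}$, so that $u<2\ell$ on $\Sigma$. Write $E_*=E_*(R)$. Lemma 2.3 gives $\int_{B_{3R}}\mathcal A^2\le CRE_*^{1/2}$.

Put $\varphi=|\nabla'u|^2/F$. From $D^2u\,\nabla u=f\nabla u-\frac12\nabla P$, Lemma 2.1 and (2.1), we get
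$$\nabla u\cdot\nabla\varphi=\frac{2fP\varphi-\nabla'u\cdot\nabla'P}{F}\ge-\frac{C|\nabla'u|\,\mathcal A}{g}.$$
Let $\eta$ be a standard cutoff between $B_{2R}$ and $B_{3R}$. Integrate the divergence of $\min(u,2\ell)\,\varphi\,\eta\,\nabla u$, and use $\min(u,2\ell)\le C\ell g$. This gives
$$\int_\Sigma\varphi\,\big(|\nabla u|^2+uf\big)\le C\ell\int_{B_{3R}}\Big(|\nabla'u|\mathcal A+\frac{|\nabla'u|^2}R\Big)\le C\ell R^{1/2}E_*^{3/4}+\frac{C\ell}RE_* .$$
Where $P\le1/2$ we have $|\nabla u|^2+uf\ge cF$. To see this, use the first term if $F\ge3/4$ and the second otherwise. So the left side controls $\int_{\Sigma\cap\{P\le1/2\}}|\nabla'u|^2$.

By (6.3), $P\le1/4$ on the top face of $\Sigma$. Integrating along vertical segments and using (2.1),
$$|\Sigma\cap\{P>1/2\}|\le C\ell^2\int_\Sigma|\nabla P|^2\le C\ell^2RE_*^{1/2}.$$
Since $|\nabla'u|\le1$ and $\ell^4R^2=R^{5/2}$, Young's inequality gives, for each $\delta>0$ and all large $R$,
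$$\int_\Sigma|\nabla'u|^2\le\delta E_*(R)+C_\delta R^{5/2}. \tag{6.6}$$

**Step 4: the limit.** Take $R_k$ from Lemma 2.5 applied to $E$. By Step 1, $R_k^{5/2}=o(E(R_k))$. Also $\limsup_k E_*(rR_k)/E(R_k)\le r^\beta$ for every $r>0$. Define
$$v_k(x)=R_k^2\,E(R_k)^{-1/2}\,\tilde u(R_kx),$$
so that $\int_{B_1}|\nabla'v_k|^2=1$.

Let $\Pi=\{y\ne0\}$. By (6.4), after subtracting a constant in each half-space, $v_k$ subconverges locally smoothly in $\Pi$ to a harmonic function $v$ with $yv_y\le0$. By (6.5) and (6.6), $\nabla'v_k\to\nabla'v$ in $L^2_{\rm loc}(\mathbb R^6)$. From now on $\nabla v$ denotes the pointwise gradient on $\Pi$. For all $r>0$,
$$\int_{B_1}|\nabla'v|^2=1,\qquad\int_{B_r}|\nabla v|^2\le Cr^\beta,\qquad\int_{B_r\cap\{|y|<\delta r\}}|\nabla v|^2\le C\omega(\delta)r^\beta. \tag{6.7}$$

**Step 5: stability in the limit.** Let $z=x\cdot\nabla v$ and
$$I(v,\eta)=\int z^2|\nabla\eta|^2-2|\nabla v|^2\eta^2-\tfrac12|\nabla v|^2\,x\cdot\nabla\eta^2+z\,\nabla v\cdot\nabla\eta^2 .$$
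We claim that for all $\eta\in C_c^\infty(\mathbb R^6)$ and $\xi\in C_c^\infty(\Pi)$,
$$I(v,\eta)+2\int\nabla(z\eta)\cdot\nabla\xi+\int|\nabla\xi|^2\ge0. \tag{6.8}$$

Test the stability of $u(R_k\,\cdot)$ with $(x'\cdot\nabla'v_k)\eta+\xi$. For large $k$ the potential vanishes on the support of $\xi$. By the identity in Step 1 and the strong convergence of $\nabla'v_k$,
$$I'(v,\eta)+2\Lambda(v,\xi)+\int|\nabla\xi|^2\ge0. \tag{6.9}$$
Here, with $a=x'\cdot\nabla'v$,
$$\Lambda(v,\xi)=\int\nabla(a\eta)\cdot\nabla\xi=\int2\nabla'v\cdot\nabla'(\eta\xi)+2a\nabla\eta\cdot\nabla\xi+a\xi\Delta\eta .$$
The last expression shows that (6.9) extends to all $\xi\in H_0^1(\Pi)$. We will show that replacing $\xi$ by $yv_y\eta+\xi$ turns the left side of (6.9) into the left side of (6.8).

Harmonic functions in $\Pi$ satisfy $\int_{B_r}y^2|D^2v|^2\le C\int_{B_{2r}}|\nabla v|^2$. The translates $v(x',y+t\operatorname{sgn}y)$ are smooth up to $\{y=0\}$ from each side. As $t\downarrow0$, their gradients converge to $\nabla v$ in $L^2_{\rm loc}(\mathbb R^6)$. Consequently $yv_y\eta\in H_0^1(\Pi)$, and both sides of the asserted identity pass to the limit along these translates. So it suffices to check the identity in $\{y>0\}$, for $v$ smooth up to the boundary.

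There $\Delta a=2\Delta'v$, so (6.2) gives $I'=\int|\nabla(a\eta)|^2+\int_{y=0}aa_y\eta^2$. Since $z=a+yv_y$, after the replacement the left side of (6.9) equals
$$\int|\nabla(z\eta+\xi)|^2+\int_{y=0}aa_y\eta^2 .$$
The function $z$ is harmonic. On $\{y=0\}$ we have $z=a$ and $z_y=a_y+v_y$. Therefore
$$\int|\nabla(z\eta)|^2+\int_{y=0}aa_y\eta^2=\int z^2|\nabla\eta|^2-\int_{y=0}zv_y\eta^2=\int z^2|\nabla\eta|^2+\int\operatorname{div}(z\eta^2\nabla v).$$
This equals $I(v,\eta)$, by $\nabla z\cdot\nabla v=|\nabla v|^2+\frac12x\cdot\nabla|\nabla v|^2$ and one more integration by parts. So (6.8) holds. By approximation it also holds for compactly supported Lipschitz $\eta$.

**Step 6: contradiction.** Take $\eta=\min(1,|x|^{-2})\zeta_R$ in (6.8). The integrand of $I$ equals $-2|\nabla v|^2$ in $B_1$, and it vanishes identically in $B_R\setminus B_1$. Define
$$\Gamma(v,\xi)=-2\int\nabla\Big(\frac{x\cdot\nabla v}{|x|^2}\Big)\cdot\nabla\xi-\int|\nabla\xi|^2 .$$
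By (6.7), for all $\xi\in C_c^\infty(\Pi\setminus\overline B_1)$,
$$2+\Gamma(v,\xi)\le C\liminf_{R\to\infty}R^{-4}\int_{B_R}|\nabla v|^2<\infty. \tag{6.10}$$
We will show that this lower limit is zero. Taking $\xi=0$ then gives the contradiction.

Let $r_j\to\infty$ and $w_j=v(r_j\,\cdot)$. By (6.7) and $\beta\le4$, along a subsequence $\nabla w_j\to\nabla w$ locally smoothly in $\Pi$ and strongly in $L^2_{\rm loc}(\mathbb R^6)$. Here $w$ is harmonic in $\Pi$, $yw_y\le0$, and $\int_{B_r}|\nabla w|^2\le Cr^4$ for all $r>0$.

Fix $\xi\in C_c^\infty(\Pi)$. Along a further subsequence, the functions $\xi_j=r_j^{-2}\xi(\cdot/r_j)$ have disjoint supports outside $\overline B_1$. By scaling and (6.10),
$$\sum_{j\le N}\Gamma(w_j,\xi)=\Gamma\Big(v,\sum_{j\le N}\xi_j\Big)\le C\qquad\text{for all }N .$$
Hence $\Gamma(w,\xi)\le0$ for every $\xi$. Replacing $\xi$ by small multiples of either sign shows that $|x|^{-2}\hat z$ is harmonic in $\Pi$, where $\hat z=x\cdot\nabla w$.

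The function $\hat z$ is itself harmonic, and $\Delta|x|^{-2}=-4|x|^{-4}$ in $\mathbb R^6$. It follows that $x\cdot\nabla\hat z=-\hat z$. So $\int_{B_r}\hat z^2/|x|^2$ is a constant multiple of $r^2$. It is also at most $Cr^4$, so letting $r\to0$ gives $\hat z=0$.

Thus $w$ is 0-homogeneous, and $w_y(\pm e_n)=0$. The harmonic function $w_y$ has a sign in each half-space, so it vanishes identically. In each half-space, $w$ is now a 0-homogeneous function of $x'$ that is continuous at $x'=0$. Hence $\nabla w=0$. By the strong convergence,
$$r_j^{-4}\int_{B_{r_j}}|\nabla v|^2=\int_{B_1}|\nabla w_j|^2\to0 .\qquad∎$$

## 7. Proofs of the rigidity results

*Proof of Theorem 1.1.* Let $u$ be stable and nonconstant. Adding dummy variables preserves stability and (4.1). So we may assume $n\ge2$, and Propositions 5.2 and 6.2 exclude (4.1) for every $n\le6$. By Proposition 4.1, $u$ is a planar front or $u=o(|x|)$.

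By Liouville's theorem, $u$ takes a value in $(0,1)$. So under (M), Theorem 1.2 excludes $u=o(|x|)$. ∎

*Proof of Corollary 1.3.* Since $\partial_nu$ is a positive Jacobi field, $u$ is stable. By Theorem 1.1 we may assume $n=7$. By Proposition 4.1 and Theorem 1.2, it suffices to exclude a blow-down $|e\cdot x|$. Suppose there is one.

As $t\to\infty$, the translates $u^t=u(\cdot+te_7)$ increase either to $+\infty$, locally uniformly, or to a solution $\bar u\ge u$. In the second case $\bar u$ is a stable solution in six variables. By Theorem 1.1 it is bounded on a half-space, which is incompatible with $\bar u\ge u$. So $u^t\to\infty$.

It follows that $u$ minimizes the energy in $B_R$ among functions $\phi\ge u$ with the same boundary values. Indeed, a minimizer $\phi$ of this obstacle problem solves the equation, because the obstacle does. Sliding $u^t$ down from $t=\infty$ and using the strong maximum principle gives $\phi=u$.

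Comparing $u$ with its harmonic replacement $\phi_R\ge u$ in $B_R$, we get
$$\int_{B_R}|\nabla(u-\phi_R)|^2\le\int_{B_R}(1-F(u)).$$
Along the blow-down sequence, the right side is $o(R^7)$. So $|e\cdot x|$ is harmonic in $B_1$, a contradiction. ∎
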